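\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}{Corollary}
\renewcommand{\thecorx}{A.\arabic{corx}}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmC}{Theorem \ref{thm:surface}}

\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\title{Orbit equivalence of pro-$p$ completions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
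We study the translation actions of a finitely generated nonabelian free group on its pro-$p$ completions. We show that for every prime $p$ this action is orbit equivalent to the action on the full profinite completion, by a map which commutes with the generators outside a set of arbitrarily small measure. In particular, the actions attached to different primes are weakly equivalent, which settles a problem recorded by Bowen and Tucker-Drob. We also characterise the free profinite actions in this orbit equivalence class. As applications, we show that each pro-$p$ completion weakly contains every measure preserving action of the free group, that the full $C^*$-norm is computed by finite $p$-groups, and that the pro-$p$ completions of surface groups produce the same equivalence relations as those of free groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A group acts by translation on each of its finite quotients, and a chain of such quotients assembles into a single action on a probability space. How much does this action remember about the quotients from which it was built? For example, the finite $p$-groups onto which a free group $F$ maps assemble into the \textbf{pro-$p$ completion} $\widehat F_p$, on which $F$ acts preserving the Haar measure. One may try to recover the prime $p$ from this action.

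The answer depends on how actions are compared. Two probability measure preserving actions $\Gamma\act(X,\mu)$ and $\Gamma\act(Y,\nu)$ are \textbf{conjugate} if some isomorphism of measure spaces $X\to Y$ is equivariant. They are \textbf{orbit equivalent} if some isomorphism carries orbits onto orbits; this also makes sense for actions of two different groups. The first action \textbf{weakly contains} the second if for every finite partition $B_1,\dots,B_k$ of $Y$, every finite $W\subseteq\Gamma$ and every $\eps>0$ there is a partition $A_1,\dots,A_k$ of $X$ with
\[
|\mu(wA_i\cap A_j)-\nu(wB_i\cap B_j)|<\eps\qquad(w\in W,\ 1\le i,j\le k).
\]
Two actions are \textbf{weakly equivalent} if each weakly contains the other. Conjugacy detects $p$, because every finite factor of $F\act\widehat F_p$ has $p$-power cardinality. We will show that orbit equivalence and weak equivalence do not.

\subsection{Motivation}
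Weak containment of actions was introduced by Kechris, and profinite actions have been among its main test cases. Kechris \cite{Kechris} proved that the action of a free group on its profinite completion $\widehat F$ weakly contains all of its measure preserving actions; see also the earlier work of Bowen \cite{Bowen03}. This is the dynamical counterpart of a theorem of Lubotzky and Shalom \cite{LS}, by which representations with finite image are dense in the unitary dual of $F$. These arguments produce arbitrary permutations of finite sets and give no control over the finite groups that arise.

When the supply of finite quotients is restricted, the known results point towards rigidity. Ab\'ert and Elek \cite{AE} showed that two weakly equivalent profinite actions are conjugate as soon as one of them is strongly ergodic, and deduced that free groups have continuum many weakly inequivalent free ergodic actions. Ozawa and Popa \cite{OP} constructed uncountably many profinite actions of a free group that are not orbit equivalent. Ioana \cite{Ioana} classified translation profinite actions with spectral gap up to orbit equivalence, proving in particular that the orbit relation of $\SL_2(\Z)\act\SL_2(\Z_p)$ remembers $p$.

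The action $F\act\widehat F_p$ factors onto an odometer, so it is not strongly ergodic and the theorems of \cite{AE} and \cite{Ioana} do not apply to it. Whether these actions are weakly inequivalent for different primes is recorded as an open problem by Bowen and Tucker-Drob \cite{BT}. To our knowledge, the same question for orbit equivalence has been open as well. The purpose of this paper is to answer both.

Our construction has a parallel in the study of conjugacy separability. Building on Remeslennikov \cite{Rem}, Ferov and Pengitore \cite[Lemmas 4.7 and 5.9]{FP} analyse an element $fb$ of a wreath product by conjugating it until the support of $f$ meets each coset of $\langle b\rangle$ at most once. They then choose a suitable finite quotient of the acting group in a prescribed pseudovariety. (This description of conjugacy goes back to Matthews \cite{Matthews}.) We use the fact that a similar conjugation makes the support \emph{sparse} when the cosets are long, and that cosets can be lengthened by extensions of $p$-groups, whatever the base group may be.

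\subsection{Statement of the main result}
A \textbf{pseudovariety} is a class $\C$ of finite groups closed under subgroups, quotients and finite direct products. We write $\widehat\Gamma_\C$ for the inverse limit of the quotients of $\Gamma$ lying in $\C$. We consider pseudovarieties that contain all finite $p$-groups for some prime $p$. Examples are the finite $p$-groups, the finite nilpotent groups, the finite solvable groups, and every nontrivial extension-closed pseudovariety.

Let $F$ be free with basis $s_1,\dots,s_r$, where $2\le r<\infty$. An isomorphism of measure spaces $\theta\colon X\to Y$ between two $F$-spaces is an \textbf{$\eps$-conjugacy} if
\[
\sum_{i=1}^r\mu\{x\mid\theta(s_ix)\neq s_i\theta(x)\}<\eps .
\]
Actions admitting an $\eps$-conjugacy for every $\eps>0$ are called approximately conjugate; see Aaserud and Popa \cite{AP}.

\begin{thmx}\label{thm:main}
Let $\C$ be a pseudovariety containing all finite $p$-groups for some prime $p$. For every $\eps>0$ there is an orbit equivalence between $F\act\widehat F_\C$ and $F\act\widehat F$ which is an $\eps$-conjugacy.
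\end{thmx}

Theorem \ref{thm:main} follows from the wreath product construction together with a recognition theorem for the action on the profinite completion. The remaining terminology is recalled in Section \ref{sec:prelim}.

\begin{thmx}\label{thm:char}
For a free ergodic profinite action $F\act X$, the following are equivalent.
\begin{enumerate}
\item It weakly contains the translation action on every finite quotient of $F$.
\item Every cocycle from its orbit relation to a finite group is an approximate coboundary.
\item It is orbit equivalent to $F\act\widehat F$.
\item For every $\eps>0$, it is orbit equivalent to $F\act\widehat F$ by an $\eps$-conjugacy.
\end{enumerate}
\end{thmx}

\subsection{Applications}
The first consequence settles the problem discussed above and strengthens the theorem of Kechris.

\begin{corx}\label{cor:weak}
For every prime $p$, the action $F\act\widehat F_p$ weakly contains every probability measure preserving action of $F$. The actions on $\widehat F_p$ and $\widehat F_q$ are weakly equivalent for all primes $p$ and $q$.
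\end{corx}

The next two concern operator algebras. The second of them strengthens the theorem of Lubotzky and Shalom.

\begin{corx}\label{cor:factor}
For all primes $p$ and $q$, the actions on $\widehat F_p$ and $\widehat F_q$ are orbit equivalent, and $L^\infty(\widehat F_p)\rtimes F\cong L^\infty(\widehat F_q)\rtimes F\cong L^\infty(\widehat F)\rtimes F$.
\end{corx}

\begin{corx}\label{cor:norm}
Fix a prime $p$. For $a\in\mathbb{C}[F]$, the norm of $a$ in the full group $C^*$-algebra is the supremum of $\|\rho(a)\|$ over the unitary representations $\rho$ of $F$ whose image is a finite $p$-group.
\end{corx}

As a last application, we identify the orbit relations coming from surface groups.

\begin{thmx}\label{thm:surface}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\ge2$, and let $\C$ be as in Theorem \ref{thm:main}. Then $\Gamma\act\widehat\Gamma_\C$ is orbit equivalent to the action of the free group of rank $2g-1$ on its profinite completion.
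\end{thmx}

\subsection{Organisation of the paper}
Section \ref{sec:prelim} collects background on measured equivalence relations. In Section \ref{sec:wreath} we use wreath products to construct almost equivariant maps from $\widehat F_p$ to an arbitrary finite quotient of $F$.

In Section \ref{sec:perturb} we show that an almost equivariant map becomes equivariant after a small change of the action which preserves the orbits. Rewiring a free group action inside its orbits is a familiar device, used for instance by Hjorth \cite{Hjorth}, Bowen \cite{Bowen15}, and Miller and Tserunyan \cite{MT}. What we need is a bound on the change that is independent of the size of the target.

In Section \ref{sec:oe} we prove Theorems \ref{thm:main} and \ref{thm:char} by successive approximation, following the pattern of Dye's theorem \cite{Dye}. The corollaries are proved in Section \ref{sec:cor}, and Theorem \ref{thm:surface} in Section \ref{sec:surface}.

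\subsection{Notation}
Probability spaces are standard, maps are measurable, automorphisms and actions preserve the measure, and null sets are ignored. Finite sets carry the uniform measure unless stated otherwise. For maps $\phi,\phi'$ defined on $(X,\mu)$, we put $d(\phi,\phi')=\mu\{x\mid\phi(x)\ne\phi'(x)\}$.

An action of $F$ is the same as a tuple $\bT=(T_1,\dots,T_r)$ of automorphisms. We write $w(\bT)$ for the automorphism given by $w\in F$, and $d(\bT,\bT')=\sum_id(T_i,T_i')$. If $|w|$ denotes the word length, then
\begin{equation}\label{eq:word}
d(w(\bT),w(\bT'))\le|w|\,d(\bT,\bT').
\end{equation}
A quotient of $F$ is regarded as an $F$-set by left translation.

\section{Profinite actions and equivalence relations}\label{sec:prelim}
This section fixes terminology. The standard facts about equivalence relations used here can be found in \cite{KM} and \cite{KechrisBook}.

An action is \textbf{profinite} if it is the inverse limit of a sequence of actions on finite sets $\Omega_n$ with invariant probability measures. The fibres of $X\to\Omega_n$ are the \textbf{cylinders} of level $n$. For an ergodic profinite action, each $\Omega_n$ may be taken transitive, so that the cylinders of a given level have equal measure. If $\Gamma$ is finitely generated and residually-$\C$, then $\Gamma\act\widehat\Gamma_\C$ is free, ergodic and profinite. Free groups and orientable surface groups are residually-$p$ for every prime $p$.

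Let $R$ be the orbit relation of an action of a countable group on $X$. Its \textbf{full group} $[R]$ consists of the automorphisms $T$ with $(Tx,x)\in R$ for almost all $x$. It is a complete metric space under $d$. If $R$ is ergodic, then its restriction to any set of positive measure is ergodic, and any two sets of equal measure are related by a measure preserving bijection whose graph lies in $R$.

A \textbf{cocycle} with values in a finite group $K$ is a map $c\colon R\to K$ satisfying $c(z,y)c(y,x)=c(z,x)$. It is an \textbf{approximate coboundary} if there are maps $k_n\colon X\to K$ such that
\begin{equation}\label{eq:cob}
\mu\{x\mid k_n(Tx)\ne c(Tx,x)k_n(x)\}\longrightarrow0
\end{equation}
for every $T\in[R]$. The set of $T$ satisfying \eqref{eq:cob} is closed under products, inverses and countable piecewise definitions. It is therefore enough to check \eqref{eq:cob} on generators of the acting group.

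\begin{definition}
The relation $R$ is \textbf{pliable} if every cocycle from $R$ to a finite group is an approximate coboundary.
\end{definition}

Pliability is an invariant of orbit equivalence. We will also need the following consequence of Gaboriau's theory of cost.

\begin{theorem}[Gaboriau \cite{Gab}]\label{thm:gab}
If $R$ is the orbit relation of a free action of $F$, then every action of $F$ with orbit relation $R$ is free.
\end{theorem}

Indeed, $R$ has cost $r$, and a graphing which attains a finite cost is a treeing.

\begin{definition}
Let $\bT$ be an action of $F$ on $X$, and let $\Sigma$ be a finite $F$-set. The \textbf{defect} of a map $\phi\colon X\to\Sigma$ is
\[
\dft_\bT(\phi)=\sum_{i=1}^r\mu\{x\mid\phi(T_ix)\ne s_i\phi(x)\}.
\]
We call $\phi$ \textbf{balanced} if all of its fibres have measure $1/|\Sigma|$.
\end{definition}

We omit the subscript when the action is clear. Directly from the definition,
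\begin{equation}\label{eq:def}
|\dft_\bT(\phi)-\dft_{\bT'}(\phi')|\le d(\bT,\bT')+2r\,d(\phi,\phi').
\end{equation}
If $\Sigma$ is a fixed transitive $F$-set and $\dft(\phi_n)\to0$, then the distribution of $\phi_n$ tends to the uniform one, since all of its limit points are invariant. If $X$ is nonatomic, any $\phi$ can be made balanced by changing it on a set whose measure is the total variation distance of its distribution from the uniform one.

\section{Wreath products}\label{sec:wreath}
Let $G$ be a finite group, and let $\Omega$ be a finite $F$-set. A \textbf{labelling} is a function $c\colon\{1,\dots,r\}\times\Omega\to G$. It defines a homomorphism from $F$ to the wreath product $G^\Omega\rtimes\Sym(\Omega)$, acting on $\Omega\times G$ by
\[
s_i(\omega,g)=(s_i\omega,\,c(i,\omega)g).
\]
Conjugating this homomorphism by $f\in G^\Omega$ replaces $c$ by the labelling
\[
c^f(i,\omega)=f(s_i\omega)^{-1}\,c(i,\omega)\,f(\omega).
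\]
Note that $(c^f)^{f'}=c^{ff'}$. The \textbf{support} $\supp(c)$ is the set on which $c\ne1$, and we put $\|c\|=|\supp(c)|/|\Omega|$.

\subsection{Shrinking supports by conjugation}
The aim of this subsection is to make $\|c\|$ small at the price of enlarging $\Omega$. We first arrange for $p$ equal labels to be met in succession, and then collect them at one place.

\begin{lemma}\label{lem:shrink}
Let $c$ be a labelling on $\Omega$, and let $p$ be a prime. There is an action of $F$ on $\Omega'=\Omega\times\Z/p\Z$, defined by a labelling with values in $\Z/p\Z$, and there is $f\in G^{\Omega'}$, such that the pullback $\tilde c$ of $c$ to $\Omega'$ satisfies
\[
\|\tilde c^{\,f}\|\le\Big(1-\frac1{2|G|}\Big)\|c\|.
\]
\end{lemma}
\begin{proof}
We may assume that $\supp(c)$ is nonempty. Choose $g\ne1$ such that $E=c^{-1}(g)$ has at least $|\supp(c)|/|G|$ elements. Define
\[
s_i(\omega,j)=\begin{cases}(s_i\omega,j+1)&\text{if }(i,\omega)\in E,\\(s_i\omega,j)&\text{otherwise,}\end{cases}
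\]
and set $f(\omega,j)=g^j$ for $0\le j<p$. Then
\[
\tilde c^{\,f}(i,(\omega,j))=\begin{cases}g^{-j}c(i,\omega)g^j&\text{if }(i,\omega)\notin E,\\1&\text{if }(i,\omega)\in E\text{ and }j<p-1,\\g^p&\text{if }(i,\omega)\in E\text{ and }j=p-1.\end{cases}
\]
The new support has at most $p|\supp(c)|-(p-1)|E|$ elements. Dividing by $p|\Omega|$ and using $(p-1)/p\ge1/2$ gives the bound.
\end{proof}

The gain in Lemma \ref{lem:shrink} does not depend on $\Omega$, so the lemma can be iterated.

\begin{proposition}\label{prop:almost}
Let $G$ be a finite quotient of $F$, let $p$ be a prime, and let $n\ge0$. There are a transitive $F$-set $\Omega$ with at most $p^n$ points, on which $F$ acts through a $p$-group, and a map $\phi\colon\Omega\to G$ with
\[
\dft(\phi)\le r\Big(1-\frac1{2|G|}\Big)^n.
\]
\end{proposition}
\begin{proof}
Let $\bar s_i$ be the image of $s_i$ in $G$. Start with the one-point $F$-set and the labelling $c(i,*)=\bar s_i$, for which $\|c\|\le r$. Apply Lemma \ref{lem:shrink} $n$ times, each time to the labelling produced by the previous step. We obtain an $F$-set $\Omega_n$ with $p^n$ points, on which $F$ acts through an iterated wreath product of copies of $\Z/p\Z$. If $\phi\colon\Omega_n\to G$ is the product of the pullbacks of the successive conjugating elements, then the final labelling is
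\[
(i,\omega)\longmapsto\phi(s_i\omega)^{-1}\,\bar s_i\,\phi(\omega).
\]
Its support is the set where $\phi(s_i\omega)\ne\bar s_i\phi(\omega)$, so $\dft(\phi)$ satisfies the stated bound on $\Omega_n$. This defect is a weighted average of the defects on the orbits, and we take for $\Omega$ an orbit with the smallest defect.
\end{proof}

\subsection{Cocycles}
We now pass from finite quotients to cocycles. For later use we do not assume ergodicity.

\begin{lemma}\label{lem:cocycle}
Let $F\act X$ be a profinite action. Suppose that for every finite quotient $G$ of $F$ there are maps $X\to G$ of arbitrarily small defect. Then for every finite group $K$, all maps $c_1,\dots,c_r\colon X\to K$ and every $\eps>0$ there is $k\colon X\to K$ with
\[
\sum_{i=1}^r\mu\{x\mid k(s_ix)\ne c_i(x)k(x)\}<\eps.
\]
In particular, the orbit relation is pliable.
\end{lemma}
\begin{proof}
The cylinders generate the measure algebra. After changing the $c_i$ on sets of total measure less than $\eps/2$, we may therefore assume that $c_i(x)=c(i,\psi(x))$, where $\psi\colon X\to\Omega$ is an equivariant map to a finite $F$-set and $c$ is a labelling with values in $K$.

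The labelling defines an action of $F$ on $\Omega\times K$. Let $G$ be the image of $F$ in $\Sym(\Omega\times K)$. It also acts on $\Omega$, compatibly with the projection. Choose $\phi\colon X\to G$ with $\dft(\phi)<\eps/2$, and put
\[
\Phi(x)=\phi(x)\cdot\big(\phi(x)^{-1}\psi(x),\,1\big)\in\Omega\times K.
\]
Then $\Phi(x)=(\psi(x),k(x))$ for some $k(x)\in K$. Whenever $\phi(s_ix)=s_i\phi(x)$, we have $\phi(s_ix)^{-1}\psi(s_ix)=\phi(x)^{-1}\psi(x)$, and hence $\Phi(s_ix)=s_i\Phi(x)$. The second coordinate of this equality reads $k(s_ix)=c_i(x)k(x)$.
\end{proof}

\section{Perturbing generators}\label{sec:perturb}
Throughout this section, $R$ is the orbit relation of a free ergodic action of $F$ on $X$. In particular, $X$ is nonatomic.

\begin{definition}
A \textbf{basis} of $R$ is a tuple $\bT\in[R]^r$ whose orbit relation is $R$.
\end{definition}

By Theorem \ref{thm:gab}, every basis defines a free action, so its members are aperiodic. We change bases by the following measurable Nielsen moves.

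\begin{lemma}\label{lem:nielsen}
Let $\bT$ be a basis, fix an index $i$, and let $D\subseteq X$. Let $E$ be the relation generated by the $T_j$ with $j\ne i$ and by the restriction of $T_i$ to $X\setminus D$. If $U\in[E]$ is the identity outside $T_iD$, then replacing $T_i$ by $UT_i$ gives a basis.
\end{lemma}
\begin{proof}
The maps $UT_i$ and $T_i$ agree on $X\setminus D$, so the new orbit relation contains $E$. It therefore contains the graph of $U$, and hence that of $T_i=U^{-1}(UT_i)$.
\end{proof}

Taking $D=X$, we see that any $U$ which preserves the orbits of $\langle T_j\mid j\ne i\rangle$ is allowed.

\subsection{Ergodic generators}
That $R$ has a basis of ergodic automorphisms is known from the work of Miller and Tserunyan \cite{MT}, which builds on a theorem of Tucker-Drob. We need a relative version involving only small perturbations, and we prove it directly.

\begin{lemma}\label{lem:generic}
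Let $E$ be a subrelation of $R$, and let $T$ be an automorphism such that $UT$ is aperiodic for all $U\in[E]$. Then for a dense set of $U\in[E]$, every $UT$-invariant set is $E$-invariant.
\end{lemma}
\begin{proof}
For an automorphism $S$, let $P_S$ be the conditional expectation onto the $S$-invariant functions in $L^2(X)$. By the mean ergodic theorem,
\[
\|P_Sf\|=\inf_{n\ge1}\Big\|\frac1n\sum_{j=0}^{n-1}f\circ S^j\Big\|.
\]
Thus $U\mapsto\|P_{UT}f\|$ is upper semicontinuous on $[E]$, and its points of continuity form a comeagre set. By Baire's theorem, a dense set of $U$ are points of continuity for all $f$ in a countable dense subset of $L^2(X)$. Since $\|P_Sf\|$ is $1$-Lipschitz in $f$, they are points of continuity for every $f$. Fix such a $U$ and put $S=UT$.

Suppose that $A$ is $S$-invariant but not $E$-invariant. Then there are a set $B\subseteq A$ of positive measure and an involution $V\in[E]$ with $VB\cap A=\emptyset$. Fix $N\ge1$. Join two points $x,y\in B$ if $y=S^jx$ or $Vy=S^jVx$ for some $j$ with $0<|j|<N$. This graph has no loops, as $S$ is aperiodic, and its degrees are less than $4N$. It therefore has a Borel colouring with $4N$ colours \cite[Proposition 4.6]{KST}. Choose a colour class $B_0$ with
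\[
\mu(B_0)\ge\mu(B)/(4N),
\]
and put $B_1=VB_0$. For $0\le j<N$, the sets $S^jB_0$ are disjoint subsets of $A$, and the sets $S^jB_1$ are disjoint subsets of $X\setminus A$. In particular, $\mu(B_0\cup B_1)\le1/N$.

Let $V_N$ agree with $V$ on $B_0\cup B_1$ and with the identity elsewhere. Put $S'=V_NS$ and $P=P_{S'}$. Since $S'A=(A\setminus B_0)\cup B_1$ and $P1_{S'A}=P1_A$, we have $P1_{B_0}=P1_{B_1}$. Call this function $h$. For $0\le j<N$ and $e\in\{0,1\}$ we have $(S')^jB_e=S^jB_e$, so
\[
P1_A\ge Nh\qquad\text{and}\qquad1-P1_A\ge Nh.
\]
As $P_S1_A=1_A$, it follows that
\[
\|P_S1_A\|^2-\|P1_A\|^2=\int P1_A\,(1-P1_A)\,d\mu\ge N^2\Big(\int h\,d\mu\Big)^2\ge\frac{\mu(B)^2}{16}.
\]
On the other hand, $S'=(V_NU)T$ and $d(V_NU,U)\le1/N$. Letting $N\to\infty$ contradicts continuity at $U$ for $f=1_A$.
\end{proof}

Apply the lemma to a member $T_i$ of a basis, with $E$ generated by the other members. The aperiodicity hypothesis holds by Lemma \ref{lem:nielsen}. For $U$ in the dense set, every $UT_i$-invariant set is invariant under the whole new basis, and so is null or conull. Hence \emph{any one member of a basis can be made ergodic by an arbitrarily small change, the others being left alone}.

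\subsection{Removing the defect}
An ergodic subrelation allows us to repair one generator.

\begin{lemma}\label{lem:repair}
Let $E\subseteq R$ be ergodic, let $\phi\colon X\to\Sigma$ be balanced, let $T$ be an automorphism, and let $s\in\Sym(\Sigma)$. Put $D=\{x\mid\phi(Tx)\ne s\phi(x)\}$. Then there is $U\in[E]$, equal to the identity outside $TD$, such that $\phi\circ UT=s\circ\phi$.
\end{lemma}
\begin{proof}
The maps $\phi$ and $\phi'=s\circ\phi\circ T^{-1}$ are balanced and agree outside $TD$. For every $\sigma\in\Sigma$, the sets $TD\cap\phi'^{-1}(\sigma)$ and $TD\cap\phi^{-1}(\sigma)$ therefore have the same measure. Map the first onto the second by a bijection with graph in $E$. Together with the identity outside $TD$, these bijections form $U\in[E]$ with $\phi\circ U=\phi'$.
\end{proof}

The difficulty in repairing all the generators is that a repaired generator is usually no longer ergodic. The transitivity of $\Sigma$ overcomes this in the last step of the next proof.

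\begin{proposition}\label{prop:correct}
Let $\bT$ be a basis, let $\Sigma$ be a finite transitive $F$-set, and let $\phi\colon X\to\Sigma$ be balanced. For every $\eta>0$ there is a basis $\bT'$ such that
\[
\dft_{\bT'}(\phi)=0\qquad\text{and}\qquad d(\bT,\bT')\le\dft_\bT(\phi)+\eta.
\]
\end{proposition}
\begin{proof}
Choose $0<\delta<\min\{\eta/5,1/|\Sigma|\}$, and let $e_i$ be the $i$-th summand of $\dft_\bT(\phi)$. We change the basis in six steps, each of which is permitted by Lemma \ref{lem:nielsen}. The letters $T_i$ always denote the current basis. To \emph{repair} $T_i$ means to apply Lemma \ref{lem:repair} to $T_i$ and $s_i$, and to replace $T_i$ by $UT_i$.

\smallskip\noindent\textbf{Step 1.} Make $T_2$ ergodic by a change of size less than $\delta$.

\smallskip\noindent\textbf{Step 2.} Repair each $T_i$ with $i\ne2$, using the orbit relation of $T_2$. The change in $T_i$ is at most $e_i$.

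\smallskip\noindent\textbf{Step 3.} Make $T_1$ ergodic by a change of size less than $\delta$. The set
\[
D=\{x\mid\phi(T_1x)\ne s_1\phi(x)\}
\]
now has measure less than $\delta$.

\smallskip\noindent\textbf{Step 4.} Repair $T_2$, using the orbit relation of $T_1$. The change is at most $e_2+\delta$.

\smallskip\noindent\textbf{Step 5.} Let $E_1$ be the relation of lying in the same $T_1$-orbit and in the same fibre of $\phi$. As $T_1$ is ergodic, every $E_1$-invariant set is a union of fibres. Apply Lemma \ref{lem:generic} to $E_1$ and $T_2$, choosing $U$ within $\delta$ of the identity, and replace $T_2$ by $UT_2$. Since $\phi\circ U=\phi$, we still have $\phi\circ T_2=s_2\circ\phi$. In addition, every $T_2$-invariant set is now a union of fibres of $\phi$.

\smallskip\noindent\textbf{Step 6.} Let $E_2$ be generated by $T_2,\dots,T_r$ and the restriction of $T_1$ to $X\setminus D$. By Step 5, an $E_2$-invariant set has the form $\phi^{-1}(\Sigma_0)$. The set $\Sigma_0$ is invariant under $s_2,\dots,s_r$. It is also invariant under $s_1$, because $\mu(D)<1/|\Sigma|$ and so every fibre meets $X\setminus D$ in positive measure. By transitivity, $\Sigma_0$ is empty or all of $\Sigma$. Thus $E_2$ is ergodic, and we use it to repair $T_1$. The resulting $U$ is the identity outside $T_1D$, as Lemma \ref{lem:nielsen} requires, and the change is less than $\delta$.

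\smallskip
The map $\phi$ is equivariant for the final basis, and the total change is at most $\sum_ie_i+5\delta$.
\end{proof}

\section{Constructing orbit equivalences}\label{sec:oe}
The goal of this section is the following statement. We allow the profinite action to come from a different group for the sake of Section \ref{sec:surface}.

\begin{theorem}\label{thm:recognition}
Let $R$ be the orbit relation of an ergodic profinite action of a countable group $\Gamma$ on $X$. Suppose that $R$ is pliable, and that it is also the orbit relation of a free action $\bS=(S_1,\dots,S_r)$ of $F$. Then for every $\eps>0$ there is a basis $\bT$ of $R$ which is conjugate to $F\act\widehat F$ and satisfies $d(\bS,\bT)<\eps$.
\end{theorem}

We keep these hypotheses until the theorem is proved.

\subsection{Refining finite models}
\begin{definition}
A \textbf{model} is a triple $(\bT,\Sigma,\phi)$, where $\bT$ is a basis of $R$, $\Sigma$ is a finite transitive $F$-set, and $\phi\colon X\to\Sigma$ satisfies $\dft_\bT(\phi)=0$. An \textbf{$\eps$-refinement} of it is a model $(\bT',\Sigma',\phi')$ together with an equivariant map $\pi\colon\Sigma'\to\Sigma$ such that $d(\bT,\bT')<\eps$ and $d(\pi\circ\phi',\phi)<\eps$.
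\end{definition}

The map in a model is automatically balanced. We need two kinds of refinement. The first uses pliability, and ensures that all finite quotients of $F$ appear in the limit.

\begin{lemma}\label{lem:enlarge}
Let $(\bT,\Sigma,\phi)$ be a model, and let $G$ be a finite quotient of $F$ through which the action on $\Sigma$ factors. For every $\eps>0$ there is an $\eps$-refinement with $\Sigma'=G$.
\end{lemma}
\begin{proof}
Fix $\sigma_0\in\Sigma$, let $K\le G$ be its stabiliser, and put $\pi(g)=g\sigma_0$. Choose $u\colon X\to G$ with $\pi\circ u=\phi$. Write $\bar w$ for the image of $w\in F$ in $G$. Since $\bT$ is free, the formula
\[
c(w(\bT)x,x)=u(w(\bT)x)^{-1}\,\bar w\,u(x)
\]
defines a cocycle on $R$. It takes values in $K$ because $\phi$ is equivariant.

Take $k_n\colon X\to K$ as in \eqref{eq:cob}, and put $\phi_n(x)=u(x)k_n(x)$. Then $\pi\circ\phi_n=\phi$. The equality $k_n(T_ix)=c(T_ix,x)k_n(x)$ is equivalent to $\phi_n(T_ix)=\bar s_i\phi_n(x)$, so $\dft_\bT(\phi_n)\to0$. As $G$ is a fixed transitive $F$-set, the distribution of $\phi_n$ tends to the uniform one. Hence there are balanced maps $\phi_n'$ with $d(\phi_n,\phi'_n)\to0$, and $\dft_\bT(\phi_n')\to0$ by \eqref{eq:def}. Apply Proposition \ref{prop:correct} to $\phi'_n$ for large $n$.
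\end{proof}

The second kind uses the profinite action of $\Gamma$, and ensures that the limit sees all of $X$.

\begin{lemma}\label{lem:resolve}
Let $(\bT,\Sigma,\phi)$ be a model, let $A\subseteq X$, and let $\eps>0$. There is an $\eps$-refinement $(\bT',\Sigma',\phi')$ such that $A$ differs from a union of fibres of $\phi'$ by a set of measure less than $\eps$.
\end{lemma}
\begin{proof}
Write $X=\varprojlim\Omega_n$, where the $\Omega_n$ are finite transitive $\Gamma$-sets. Let $\psi_n\colon X\to\Omega_n$ be the projection, and let $[\omega]=\psi_n^{-1}(\omega)$. We carry out a construction for each large $n$, and $o(1)$ refers to $n\to\infty$.

Choose $\gamma_i\colon X\to\Gamma$ with $T_ix=\gamma_i(x)x$. The map $\tau=(\gamma_1,\dots,\gamma_r,\phi,1_A)$ takes countably many values. Call $\omega\in\Omega_n$ \emph{regular} if $\tau$ takes a single value on more than half of $[\omega]$. Denote this value by $\tau(\omega)$, and its components by $\gamma_i(\omega)$, $\phi(\omega)$ and $1_A(\omega)$. Let $\Omega_n^*$ be the set of regular points, and put
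\[
X_n=\{x\mid\psi_n(x)\in\Omega_n^*\text{ and }\tau(x)=\tau(\psi_n(x))\}.
\]
By the martingale convergence theorem, $\mu(X_n)=1-o(1)$.

\smallskip\noindent\textbf{Step 1: a finite $F$-set over $\Sigma$.}
For $\omega\in\Omega_n^*$, put $t_i\omega=\gamma_i(\omega)\omega$. The set $T_i([\omega]\cap X_n)$ fills more than half of $[t_i\omega]$. Consequently $t_i$ is injective on $\Omega_n^*$. If $t_i\omega$ is regular too, then this set meets $[t_i\omega]\cap X_n$ in positive measure, so $\phi(t_i\omega)=s_i\phi(\omega)$.

Since $\phi$ is balanced on $X$, each fibre of $\phi\colon\Omega_n^*\to\Sigma$ has $(1+o(1))|\Omega_n|/|\Sigma|$ points. By adding $o(|\Omega_n|)$ new points, we extend this to a map $\pi\colon\Sigma'\to\Sigma$ whose fibres have equal size. The restriction of $t_i$ to $\{\omega\in\Omega_n^*\mid t_i\omega\in\Omega_n^*\}$ now extends to a permutation of $\Sigma'$ carrying $\pi^{-1}(\sigma)$ onto $\pi^{-1}(s_i\sigma)$ for each $\sigma$. Let $s_i$ act by this permutation. Then $\pi$ is equivariant.

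Define $\phi'\colon X\to\Sigma'$ to be $\psi_n$ on $X_n$ and constant elsewhere. If $x$ and $T_ix$ lie in $X_n$, then $\phi'(T_ix)=s_i\phi'(x)$. Hence each of the following is $o(1)$:
\begin{itemize}
\item[(a)] $\dft_\bT(\phi')$;
\item[(b)] $d(\pi\circ\phi',\phi)$;
\item[(c)] the distance from $A$ to a suitable union of fibres of $\phi'$;
\item[(d)] the total variation distance of the distribution of $\phi'$ from the uniform distribution on $\Sigma'$.
\end{itemize}

\smallskip\noindent\textbf{Step 2: transitivity.}
Fix $\ell\ge1$. As $T_1$ is aperiodic, for all $x$ outside a set of measure $o(1)$ the points $x,T_1x,\dots,T_1^\ell x$ lie in $X_n$ and in distinct cylinders of level $n$. For such $x$, the orbit of $\phi'(x)$ has more than $\ell$ points. By (d), the number of orbits in $\Sigma'$ is at most $(1/\ell+o(1))|\Sigma'|$. Since $\ell$ is arbitrary, this number is $o(|\Sigma'|)$.

Fix $\sigma_0\in\Sigma$. Every orbit maps onto $\Sigma$, so we may choose one point of $\pi^{-1}(\sigma_0)$ in each orbit. Let $\kappa$ be a cycle through the chosen points, and replace the permutation $s_1$ of $\Sigma'$ by $s_1\kappa$. This merges the $s_1$-cycles through the chosen points into one cycle and leaves the other cycles unchanged. Thus $\Sigma'$ becomes transitive, while $\pi$ remains equivariant. By (d), the defect of $\phi'$ grows by $o(1)$.

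\smallskip\noindent\textbf{Step 3: correction.}
By (d), we can make $\phi'$ balanced by a change of size $o(1)$, after which (a), (b) and (c) are still $o(1)$. The bound in Proposition \ref{prop:correct} does not involve $|\Sigma'|$, so for large $n$ that proposition gives the required basis $\bT'$.
\end{proof}

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorem \ref{thm:recognition}]
Let $A_0,A_1,\dots$ be a sequence in which each member of a countable dense subset of the measure algebra of $X$ occurs infinitely often. We construct models $(\bT^n,G_n,\phi_n)$, where $G_n=F/N_n$ is a finite quotient, together with numbers $\delta_n>0$. We begin with $\bT^0=\bS$ and $G_0=\{1\}$.

Suppose that the $n$-th model is given. Since $\bT^n$ is a basis, there is a finite set $W\subseteq F$ such that, for $x$ outside a set of measure at most $2^{-n}$, each $S_ix$ equals $w(\bT^n)x$ for some $w\in W$. By \eqref{eq:word}, there is $\delta_n>0$ with the following property.
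\begin{itemize}
\item[$(*)$] If $d(\bT,\bT^n)\le2\delta_n$, then for $x$ outside a set of measure at most $2^{1-n}$, all the points $S_ix$ lie in the $\bT$-orbit of $x$.
\end{itemize}
We also require that $\delta_0<\eps/2$, and that $\delta_n\le\delta_{n-1}/2$ for $n\ge1$.

Apply Lemma \ref{lem:resolve} to $A_n$ and then Lemma \ref{lem:enlarge}, both with error $\delta_n/2$. In the second application, choose $N_{n+1}$ inside every subgroup of $F$ of index at most $n+1$. The result is a $\delta_n$-refinement $(\bT^{n+1},G_{n+1},\phi_{n+1})$ such that $A_n$ is within $\delta_n$ of a union of fibres of $\phi_{n+1}$.

As $[R]$ is complete, the tuples $\bT^n$ converge to some $\bT\in[R]^r$, and $d(\bT,\bT^n)\le2\delta_n$ for all $n$. In particular, $d(\bS,\bT)<\eps$. By $(*)$, the tuple $\bT$ is a basis.

For $m\ge n$, let $\pi_{m,n}\colon G_m\to G_n$ be the composite of the refinement maps. The maps $\pi_{m,n}\circ\phi_m$ converge, as $m\to\infty$, to a map $\theta_n\colon X\to G_n$ with $d(\theta_n,\phi_n)\le2\delta_n$. Each $\pi_{m,n}\circ\phi_m$ is equivariant for $\bT^m$, so $\theta_n$ is equivariant for $\bT$ by \eqref{eq:def}. The $\theta_n$ are compatible, and define an equivariant map
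\[
\theta\colon X\to\varprojlim G_n.
\]
The subgroups $N_n$ are cofinal among the finite index subgroups of $F$. Choosing a base point therefore identifies the inverse limit, as an $F$-space, with $\widehat F$. The measure $\theta_*\mu$ is invariant under the dense subgroup $F$, so it is the Haar measure.

Finally, $A_n$ is within $2\delta_n$ of a union of fibres of $\theta_{n+1}$. By the choice of the sequence $(A_n)$, the embedding of measure algebras induced by $\theta$ has dense image, and so is onto. Hence $\theta$ is an isomorphism of measure spaces, and it conjugates $\bT$ to $F\act\widehat F$.
\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{thm:char}]
Assume (1). Applying the definition of weak containment to the partition of a finite quotient $G$ into points gives maps $X\to G$ of arbitrarily small defect. Lemma \ref{lem:cocycle} then gives (2).

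Assume (2), and let $\bS$ be the given action. Theorem \ref{thm:recognition}, with $\Gamma=F$, provides a basis $\bT$ and a conjugacy $\theta$ from $\bT$ to $F\act\widehat F$. As $\bS$ and $\bT$ have the same orbits and $d(\bS,\bT)<\eps$, the map $\theta$ is both an orbit equivalence and an $\eps$-conjugacy for $\bS$. This is (4).

Condition (4) contains (3). It also implies (1). Indeed, an $\eps$-conjugacy commutes with $w\in F$ outside a set of measure at most $|w|\eps$, so approximately conjugate actions are weakly equivalent; and every finite quotient of $F$ is a factor of $\widehat F$.

Lastly, $F\act\widehat F$ satisfies (1), hence (2). Since (2) depends only on the orbit relation, (3) implies (2).
\end{proof}

We can now prove the main theorem, which we first recall.

\begin{thmA}
Let $\C$ be a pseudovariety containing all finite $p$-groups for some prime $p$. For every $\eps>0$ there is an orbit equivalence between $F\act\widehat F_\C$ and $F\act\widehat F$ which is an $\eps$-conjugacy.
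\end{thmA}
\begin{proof}
The action $F\act\widehat F_\C$ is free, ergodic and profinite. Let $G$ be a finite quotient of $F$. Each $F$-set $\Omega$ given by Proposition \ref{prop:almost} is a factor of $\widehat F_\C$, because $F$ acts on it transitively through a $p$-group. Composing, we obtain maps $\widehat F_\C\to G$ of arbitrarily small defect. By Lemma \ref{lem:cocycle}, the action satisfies condition (2) of Theorem \ref{thm:char}, and therefore condition (4).
\end{proof}

\section{Weak containment and operator algebras}\label{sec:cor}
We recall the two results on the full profinite completion that we need.

\begin{theorem}[Kechris \cite{Kechris}]\label{thm:kechris}
The action $F\act\widehat F$ weakly contains every probability measure preserving action of $F$.
\end{theorem}

\begin{theorem}[Lubotzky--Shalom \cite{LS}]\label{thm:ls}
The norm of $a\in\mathbb{C}[F]$ in the full group $C^*$-algebra is the supremum of $\|\rho(a)\|$ over the unitary representations $\rho$ with finite image.
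\end{theorem}

\begin{proof}[Proof of Corollaries \ref{cor:weak} and \ref{cor:factor}]
By Theorem \ref{thm:main}, each action $F\act\widehat F_p$ is approximately conjugate, and hence weakly equivalent, to $F\act\widehat F$. Corollary \ref{cor:weak} now follows from Theorem \ref{thm:kechris}. Each of these actions is also orbit equivalent to $F\act\widehat F$, and orbit equivalent free actions have isomorphic crossed products \cite{Singer}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:norm}]
Let $\rho$ be a unitary representation of a finite quotient $G$ of $F$ on a space $V$, and let $v\in V$ be a unit vector. Take $\phi\colon\Omega\to G$ as in Proposition \ref{prop:almost}. The representation $\lambda$ of $F$ on $L^2(\Omega,V)$ given by $(\lambda(w)\xi)(\omega)=\xi(w^{-1}\omega)$ has a finite $p$-group as its image. Consider the unit vector $\xi(\omega)=\rho(\phi(\omega))^{-1}v$.

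Outside a set of measure at most $|w|\dft(\phi)$ we have $\phi(w^{-1}\omega)=w^{-1}\phi(\omega)$, and there $\langle\xi(w^{-1}\omega),\xi(\omega)\rangle=\langle\rho(w)v,v\rangle$. Hence
\[
|\langle\lambda(w)\xi,\xi\rangle-\langle\rho(w)v,v\rangle|\le2|w|\dft(\phi).
\]
Applying this to the words in the support of $a^*a$, we see that $\|\lambda(a)\xi\|\to\|\rho(a)v\|$ as $\dft(\phi)\to0$. The claim follows from Theorem \ref{thm:ls}.
\end{proof}

\section{Completions of surface groups}\label{sec:surface}
To apply Theorem \ref{thm:recognition} to a surface group, we need its orbit relations to come from free groups. This is a combination of three known results.

\begin{theorem}\label{thm:treeable}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\ge2$. The orbit relation of a free ergodic action of $\Gamma$ is the orbit relation of a free action of the free group of rank $2g-1$.
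\end{theorem}

Indeed, such a relation is treeable by Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}, and it has cost $2g-1$ by Gaboriau \cite{Gab}. By Hjorth \cite{Hjorth}, an ergodic treeable relation of integer cost $r$ is the orbit relation of a free action of the free group of rank $r$.

\begin{thmC}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\ge2$, and let $\C$ be as in Theorem \ref{thm:main}. Then $\Gamma\act\widehat\Gamma_\C$ is orbit equivalent to the action of the free group of rank $2g-1$ on its profinite completion.
\end{thmC}
\begin{proof}
Put $X=\widehat\Gamma_\C$. By Theorems \ref{thm:recognition} and \ref{thm:treeable}, it is enough to show that the orbit relation $R$ is pliable. Write
\[
\Gamma=\langle t,b,y_1,\dots,y_{2g-2}\mid tbt^{-1}=bw\rangle,\qquad w=[y_1,y_2]\cdots[y_{2g-3},y_{2g-2}],
\]
and put $z^{(j)}=t^jzt^{-j}$ for $z\in\Gamma$. Let $\chi\colon\Gamma\to\Z$ be the exponent sum in $t$. Fix a power $m$ of $p$, and let $L$ be generated by $b$ and the elements $y_i^{(j)}$ with $0\le j<m$. As $b^{(j+1)}=b^{(j)}w^{(j)}$, the group $L$ contains $b^{(j)}$ for $0\le j<m$.

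\smallskip\noindent\textbf{Step 1: $L$ is free and is a retract of $\Delta=\chi^{-1}(pm\Z)$.}
By the Reidemeister--Schreier method, $\Delta$ has generators $u=t^{pm}$, $b$ and $y_i^{(j)}$ for $0\le j<pm$, subject to the single relation
\[
ubu^{-1}=b\,w^{(0)}w^{(1)}\cdots w^{(pm-1)}.
\]
Define a homomorphism from $\Delta$ to the free group on the listed generators of $L$ as follows. Send those generators to themselves and $u$ to $1$. Choose the images of the $y_i^{(j)}$ with $j\ge m$ so that $w^{(m)}\cdots w^{(pm-1)}$ is sent to $(w^{(0)}\cdots w^{(m-1)})^{-1}$. This is possible because the latter is a product of $m(g-1)$ commutators and $(p-1)m\ge m$. The relation is respected, and the claim follows.

\smallskip\noindent\textbf{Step 2: Lemma \ref{lem:cocycle} applies to $L\act X$.}
Let $\Omega$ be a finite transitive $L$-set on which $L$ acts through a $p$-group. The retraction extends this action to $\Delta$. Let $N$ be the normal core in $\Gamma$ of the kernel of the extended action. Since $\Delta$ is normal of $p$-power index, $\Gamma/N$ is a finite $p$-group.

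Each $L$-orbit in $\Gamma/N$ is isomorphic to $L/(L\cap N)$, and $L\cap N$ acts trivially on $\Omega$. Hence there is an $L$-equivariant map $X\to\Gamma/N\to\Omega$. By Proposition \ref{prop:almost} for the free group $L$, every finite quotient of $L$ receives maps from $X$ of arbitrarily small defect, as required.

\smallskip\noindent\textbf{Step 3: cocycles of $R$.}
Let $c\colon R\to K$ be a cocycle with $K$ finite, and let $Z=\{b,y_1,\dots,y_{2g-2}\}$. By Step 2 and the cocycle identity, there is $k\colon X\to K$ such that
\begin{equation}\label{eq:L}
k(z^{(j)}x)=c(z^{(j)}x,x)\,k(x)\qquad(z\in Z,\ 0\le j<m)
\end{equation}
for all $x$ outside a set of measure at most $1/m^2$.

Let $X_0$ be the kernel of the map $X\to\Z/m\Z$ induced by $\chi$. It is $L$-invariant, and the sets $t^{-j}X_0$ with $0\le j<m$ partition $X$. Define
\[
k_m(t^{-j}x)=c(t^{-j}x,x)\,k(x)\qquad(x\in X_0,\ 0\le j<m).
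\]
The equality $k_m(t^{-1}y)=c(t^{-1}y,y)k_m(y)$ holds for every $y\notin t^{1-m}X_0$. Next, let $y=t^{-j}x$, where $x\in X_0$ satisfies \eqref{eq:L}. For $z\in Z$ we have $zy=t^{-j}z^{(j)}x$, so
\[
k_m(zy)=c(zy,z^{(j)}x)\,k(z^{(j)}x)=c(zy,x)\,k(x)=c(zy,y)\,k_m(y).
\]
For each generator in $Z\cup\{t^{-1}\}$, the measure in \eqref{eq:cob} is therefore at most $1/m$. Letting $m\to\infty$ shows that $c$ is an approximate coboundary.
\end{proof}

\section{Final Comments}
The error $\eps$ in Theorem \ref{thm:main} cannot in general be removed, since the actions on $\widehat F_p$ and $\widehat F_q$ have no nontrivial finite factor in common when $p\ne q$. Our construction also discards null sets at every stage. We do not know whether the orbit relations on $\widehat F_p$ and $\widehat F_q$ are Borel isomorphic on the whole space.

\begin{thebibliography}{99}
\bibitem{AP} A. N. Aaserud and S. Popa, \emph{Approximate equivalence of group actions}, Ergodic Theory Dynam. Systems 38 (2018).
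\bibitem{AE} M. Ab\'ert and G. Elek, \emph{Dynamical properties of profinite actions}, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem{Bowen03} L. Bowen, \emph{Periodicity and circle packings of the hyperbolic plane}, Geom. Dedicata 102 (2003).
\bibitem{Bowen15} L. Bowen, \emph{Weak density of orbit equivalence classes of free group actions}, Groups Geom. Dyn. 9 (2015).
\bibitem{BT} L. Bowen and R. Tucker-Drob, \emph{The space of stable weak equivalence classes of measure-preserving actions}, arXiv preprint (2017).
\bibitem{CGMT} C. T. Conley, D. Gaboriau, A. S. Marks and R. D. Tucker-Drob, \emph{One-ended spanning subforests and treeability of groups}, arXiv:2104.07431.
\bibitem{Dye} H. A. Dye, \emph{On groups of measure preserving transformations. I}, Amer. J. Math. 81 (1959).
\bibitem{FP} M. Ferov and M. Pengitore, \emph{Quantifying conjugacy separability in wreath products of groups}, Q. J. Math. 73 (2022).
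\bibitem{Gab} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. 139 (2000).
\bibitem{Hjorth} G. Hjorth, \emph{A lemma for cost attained}, Ann. Pure Appl. Logic 143 (2006).
\bibitem{Ioana} A. Ioana, \emph{Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap}, J. Eur. Math. Soc. 18 (2016).
\bibitem{KechrisBook} A. S. Kechris, \emph{Global aspects of ergodic group actions}, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.
\bibitem{Kechris} A. S. Kechris, \emph{Weak containment in the space of actions of a free group}, Israel J. Math. 189 (2012).
\bibitem{KM} A. S. Kechris and B. D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.
\bibitem{KST} A. S. Kechris, S. Solecki and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999).
\bibitem{LS} A. Lubotzky and Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, Contemp. Math. 347 (2004).
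\bibitem{Matthews} J. Matthews, \emph{The conjugacy problem in wreath products and free metabelian groups}, Trans. Amer. Math. Soc. 121 (1966).
\bibitem{MT} B. D. Miller and A. Tserunyan, \emph{Edge sliding and ergodic hyperfinite decomposition}, arXiv preprint (2017).
\bibitem{OP} N. Ozawa and S. Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).
\bibitem{Rem} V. N. Remeslennikov, \emph{Finite approximability of groups with respect to conjugacy}, Siberian Math. J. 12 (1971).
\bibitem{Singer} I. M. Singer, \emph{Automorphisms of finite factors}, Amer. J. Math. 77 (1955).
\end{thebibliography}

\end{document}
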